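\documentclass[letterpaper,DIV=15]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\spec}{spec}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title{Haldane Pseudopotentials:\\ A Spectral Gap on Cylinders of Every Radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
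We prove Haldane's gap conjecture in the cylinder geometry for all fermionic Laughlin states. For every odd $q\geq 3$ and every radius, the untruncated pseudopotential with maximal filling $1/q$ has a spectral gap above its zero modes, uniformly in the length of the cylinder and in the number of particles. The gap does not close between any finite radius and the Tao--Thouless limit. The proof needs neither a thin cylinder nor computer assistance. We construct an invertible, non-unitary, quasi-local map which factorizes the whole space of zero modes, and we show that a chain of bounded, commuting, local idempotents is always gapped.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Laughlin's theory \cite{Laughlin} of electrons at filling $1/q$, with $q\geq3$ odd, rests on the $q$th power of the Vandermonde determinant
\[
\Delta(w)\coloneqq\prod_{1\leq i<j\leq N}(w_j-w_i).
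\]
Haldane \cite{Haldane} and Trugman and Kivelson \cite{TK} found non-negative pair interactions, the pseudopotentials, whose zero-energy states are the products of $\Delta^q$ with symmetric functions. Haldane's gap conjecture asserts that the rest of the spectrum stays away from zero as the system grows; see \cite{Rougerie} for a review. This property makes the Laughlin state incompressible.

The first uniform bounds were obtained by Nachtergaele, Warzel and Young \cite{NWY,WY22,WY23} for finite-range truncations of the lowest pseudopotentials, which model thin cylinders and tori. For the untruncated interaction with $q=3$, the conjecture was recently proved on the sphere and in the plane \cite{OpenAI}; see also \cite{Gao,SK}. These proofs reduce the problem to finite positivity certificates specific to that interaction. Shi and Xue \cite{SX} treat $q=3$ on sufficiently thin tori by perturbation theory. We know of no uniform bound in the literature for an untruncated pseudopotential with $q\geq5$, and of none on a cylinder of arbitrary radius.

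Our starting point is the work of Schraven and Warzel \cite{SW}. Extending \cite{JLS}, they show that the expansion coefficients of the zero modes factorize at renewal points, and they estimate these coefficients on thin cylinders. They propose this structure as a step towards the gap conjecture on the cylinder. Here we prove that conjecture for all odd $q$ and all radii.

\subsection{Pseudopotentials in the cylinder geometry}

We use the units of \cite{SW}. On the cylinder of radius $\gamma^{-1}$, the lowest Landau level has an orthonormal basis of orbitals proportional to $e^{-\gamma^2k^2/2}w^k$, where $w=e^{\gamma z}$ and $k\in\Z$. Let $c_k$ be the associated fermionic annihilation operators. For couplings $V_1,V_3,\dots,V_{q-2}>0$, the pseudopotential is
\begin{equation}\label{eq:H}
H_\gamma\coloneqq\sum_{\substack{0<m<q\\ m\text{ odd}}}V_m\sum_{s\in\Z}Q_{m,s}^*Q_{m,s},
\qquad
Q_{m,s}\coloneqq\sum_{\substack{k<l\\ k+l=s}}\mathfrak h_m\Big(\frac{\gamma(l-k)}{\sqrt2}\Big)\,c_lc_k .
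\end{equation}
Here $\mathfrak h_m(x)$ is the $m$th Hermite polynomial times $e^{-x^2/2}$, cf.\ \cite{RH,ONDS}. For an interval $\Lambda\subseteq\Z$, finite or not, $H_{\gamma,\Lambda}$ is the operator on the Fock space of the orbitals in $\Lambda$ obtained by restricting the sums to $k,l\in\Lambda$. It conserves the particle number $N$ and is bounded for fixed $N$. Its quadratic form is the restriction of that of $H_\gamma$.

A second normalization of the same constraints has a limit as $\gamma\to\infty$. For $g\in\{1,\dots,q-1\}$, let $p_g$ be the odd polynomial of degree at most $q-2$ with $p_g(g')=\delta_{g,g'}$ for all $g'\in\{1,\dots,q-1\}$ of the same parity as $g$. Set
\begin{equation}\label{eq:Htilde}
\widetilde H_\gamma\coloneqq\sum_{g=1}^{q-1}\ \sum_{s\in g+2\Z}R_{g,s}^*R_{g,s},
\qquad
R_{g,s}\coloneqq\sum_{\substack{k<l\\ k+l=s}}p_g(l-k)\,e^{-\gamma^2((l-k)^2-g^2)/4}\,c_lc_k .
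\end{equation}
Only terms with $l-k\geq g$ occur in $R_{g,s}$. The limit $\gamma=\infty$ is therefore the classical Tao--Thouless Hamiltonian $\widetilde H_\infty=\sum_{0<l-k<q}c_k^*c_kc_l^*c_l$. By interpolation, $Q_{m,s}=\sum_{g}\mathfrak h_m(\gamma g/\sqrt2)R_{g,s}$, where $g$ has the parity of $s$. For either parity, this is an invertible change of basis which is continuous in $\gamma$. Hence
\begin{equation}\label{eq:equiv}
c\,\widetilde H_{\gamma,\Lambda}\leq H_{\gamma,\Lambda}\leq c^{-1}\widetilde H_{\gamma,\Lambda}
\end{equation}
with $c>0$ independent of $\Lambda$ and locally uniform in $\gamma\in(0,\infty)$.

\subsection{The spectral gap at every radius}

\begin{theorem}\label{thm:gap}
Let $q\geq3$ be odd, $\gamma>0$ and $V_1,\dots,V_{q-2}>0$. There is $\delta>0$ such that for every interval $\Lambda\subseteq\Z$, on the entire Fock space,
\[
\spec(H_{\gamma,\Lambda})\subseteq\{0\}\cup[\delta,\infty).
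\]
One may choose $\delta$ uniformly for $\gamma$ in compact subsets of $(0,\infty)$.
\end{theorem}

The bound holds above the whole kernel, with any number of quasi-holes. At maximal filling it has the following consequences. We write $E_\Lambda(N)$ for the $N$-particle ground-state energy of $H_{\gamma,\Lambda}$.

\begin{cor}\label{cor:charge}
Let $N\geq2$ and $\Lambda=\{0,\dots,q(N-1)\}$. The Laughlin state is the unique $N$-particle ground state of $H_{\gamma,\Lambda}$, and every normalized $N$-particle state orthogonal to it has energy at least $\delta$. Moreover, the charge gap satisfies
\[
E_\Lambda(N+1)+E_\Lambda(N-1)-2E_\Lambda(N)\geq\delta .
\]
\end{cor}

We deduce both statements from an estimate which is uniform down to radius zero.

\begin{theorem}\label{thm:uniform}
Let $q\geq3$ be odd and $\gamma_0>0$. There is $C<\infty$ such that
\begin{equation}\label{eq:main}
\dist\big(\psi,\ker\widetilde H_{\gamma,\Lambda}\big)^2\leq C\,\langle\psi,\widetilde H_{\gamma,\Lambda}\psi\rangle
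\end{equation}
for all $\gamma\in[\gamma_0,\infty]$, all intervals $\Lambda\subseteq\Z$, all $N$, and all $N$-particle states $\psi$ in the orbitals $\Lambda$.
\end{theorem}

These three results are proved in Subsection~\ref{sec:final}.

\begin{rem}
It has long been argued that the Laughlin state on a cylinder is adiabatically connected to the Tao--Thouless crystal \cite{RH,Seidel,BK}. Interpolating linearly from $H_\gamma$ to $\widetilde H_\gamma$ and then sending $\gamma\to\infty$ gives such a path. By \eqref{eq:equiv} and Theorem~\ref{thm:uniform}, the gap along it is bounded below independently of the system size.
\end{rem}

\subsection{Factorization and commuting idempotents}

The factorization in \cite{SW} concerns individual zero modes, and the irreducible segments are only shown to be small when $\gamma$ is large. We replace it by an operator identity. Group the particles, in their order along the cylinder, into blocks of about $r$ particles. We construct an invertible operator $S$ which maps the products of zero modes of the blocks onto the zero modes of the whole system. It is generated by explicit Euler vector fields in the elementary symmetric polynomials. Near each block boundary, $S$ need not be close to the identity, but the generator is quasi-local with a bound independent of $r$.

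Conjugating the block projections by $S$ describes the zero modes as the common kernel of commuting idempotents. These are not self-adjoint, and their norms may be large. The following general result shows that the size of the norms does not matter. It takes the place of a small parameter.

\begin{theorem}\label{thm:idem}
For every $K\geq1$ there is $C_K<\infty$ with the following property. Let $B_1,\dots,B_M$ be operators on a Hilbert space with
\[
B_j^2=B_j,\qquad \|B_j\|\leq K,\qquad [B_i,B_j]=0\ \text{ for all }i,j,\qquad [B_i,B_j^*]=0\ \text{ if }|i-j|\geq2 .
\]
Then $\dist\big(\psi,\bigcap_j\ker B_j\big)^2\leq C_K\sum_j\|B_j\psi\|^2$ for all $\psi$.
\end{theorem}

The proof, in Section~\ref{sec:idem}, verifies the hypothesis of Nachtergaele's martingale method \cite{Nachtergaele}; see also \cite{KL}. A version of Knabe's argument \cite{Knabe} then allows small tails. Non-unitary conjugations of frustration-free models have been used before, for example in \cite{WKS}. The comparison of the idempotents with the pseudopotential, in Section~\ref{sec:compare}, adapts a telescoping argument from the stability theory of gapped phases \cite{BHM}.

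\subsection{Outlook}

Two questions are not settled here. First, our estimates use the Pauli principle, and we make no claim for bosons ($q$ even). Second, our bound deteriorates rapidly as the radius grows, so it does not imply the planar result of \cite{OpenAI}. A bound independent of the radius is not expected for all $q$, since simulations indicate that the plasma associated with $\Delta^q$ crystallizes near $q=70$ \cite{Caillol}. It would be interesting to know whether the generator of Section~\ref{sec:generator} has an analogue for the Moore--Read and Read--Rezayi states.

\section{Zero modes, squeezing and locality}\label{sec:prelim}

This section fixes the notation and treats a bounded number of particles. From now on $q$ and $\gamma_0$ are fixed, and $\gamma_0\leq\gamma<\infty$. Constants $C$ may change from line to line. They depend only on $q$, $\gamma_0$ and the parameters shown as subscripts.

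\subsection{Zero modes and dominance order}

Let $\cX_N$ be the set of strictly increasing $\lambda\in\Z^N$. We call the index $i$ of $\lambda_i$ a \emph{label}. The Slater basis identifies the $N$-particle space with $\cH=\ell^2(\cX_N)$. We write $\cH_\Lambda$ for the subspace with all particles in $\Lambda$. Every $\psi\in\cH$ is extended antisymmetrically to $\Z^N$. If $\psi$ is finitely supported, its wavefunction is, up to a constant, the Laurent polynomial
\begin{equation}\label{eq:wave}
\Psi(w)=\sum_{\lambda\in\Z^N}\psi(\lambda)\,e^{-\gamma^2|\lambda|^2/2}\,w^\lambda ,
\end{equation}
where $|\cdot|$ is the Euclidean norm.

The equations $R_{g,s}\psi=0$ say that $p(w_2\partial_2-w_1\partial_1)\Psi$ vanishes at $w_1=w_2$ for all odd polynomials $p$ of degree less than $q$. For even $p$ this holds by antisymmetry. The equations are therefore equivalent to $\Psi=\Delta^qF$ with a symmetric Laurent polynomial $F$. Let $\cG$ be the space of these finitely supported zero modes, and $\cG_\Lambda\coloneqq\cG\cap\cH_\Lambda$.

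For $v\in\Z^N$ put $D_k(v)\coloneqq v_1+\dots+v_k$. The cone of squeezings and the \emph{area} of a squeezing are
\[
\cC\coloneqq\{v\in\Z^N:\ D_k(v)\geq0\text{ for }k<N,\ D_N(v)=0\},\qquad A(v)\coloneqq\sum_{k<N}D_k(v).
\]
With $y_k\coloneqq w_k/w_{k+1}$ we have $w^v=\prod_ky_k^{D_k(v)}$ for $v\in\cC$. We call $k$ a \emph{bond} of $v$ if $D_k(v)\geq1$. Summation by parts gives, as in \cite{JLS,SW},
\begin{equation}\label{eq:gauss}
|\mu-v|^2-|\mu|^2=|v|^2+2A_\mu(v),\qquad A_\mu(v)\coloneqq\sum_{k<N}D_k(v)(\mu_{k+1}-\mu_k)\geq A(v),
\end{equation}
for $\mu\in\cX_N$ and $v\in\cC$. An operator $T$ is \emph{triangular} if its matrix element $T(\mu,\lambda)$ vanishes unless $\mu-\lambda\in\cC$. Such operators form a closed algebra and leave every $\cH_\Lambda$ invariant.

Call $\lambda\in\cX_N$ a \emph{root} if $\lambda_{i+1}-\lambda_i\geq q$ for all $i$. For a root, put $b_i=\lambda_i-q(i-1)$ and $\Psi_\lambda\coloneqq\Delta^qm_b$, where $m_b$ is the sum of the distinct permutations of $w^b$. Let $\psi_\lambda$ be the corresponding vector. Then $w^{-\lambda}\Psi_\lambda$ is a polynomial in the $y_k$ with constant term one. Comparing the highest and lowest degrees in a single variable shows that
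\begin{equation}\label{eq:basis}
\{\psi_\lambda:\ \lambda\text{ a root contained in }\Lambda\}\quad\text{is a basis of }\cG_\Lambda .
\end{equation}
Up to normalization, these are the wavefunctions studied in \cite{SW}.

\subsection{Locality in the particle label}

We measure locality in terms of labels rather than orbitals.

\begin{defn}
For integers $a<b$, let $\cA_{[a,b]}$ be the set of bounded operators $T$ on $\cH$ such that $T(\mu,\lambda)=0$ unless $\mu_i=\lambda_i$ for all labels $i\notin(a,b)$, and such that in this case $T(\mu,\lambda)$ depends only on the $\mu_i,\lambda_i$ with $i\in[a,b]$.
\end{defn}

These are closed $*$-algebras which increase with the interval. Once $\lambda_b$ is fixed, both $\cH$ and $\cH_\Lambda$ are tensor products of a space for the labels below $b$ and one for those above $b$. Hence, for $1\leq b\leq N$,
\begin{equation}\label{eq:commute}
\text{elements of $\cA_{[a,b]}$ and $\cA_{[b,c]}$ commute, and so do their compressions to $\cH_\Lambda$.}
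\end{equation}

We also need to control how far an operator moves the outermost particles. For an interval $[p,p']$ of orbitals, possibly unbounded, the \emph{overhang} of $\lambda$ is $h(\lambda)\coloneqq(p-\lambda_1)_++(\lambda_N-p')_+$. For $\theta\geq0$ set
\[
\|T\|_\theta\coloneqq\sup_{[p,p']}\|e^{-\theta h}Te^{\theta h}\| .
\]
This is a Banach algebra norm, and $\|T\|\leq\|T\|_\theta$.

\begin{lemma}\label{lem:shift}
Let $v\in\Z^N$ and $(T\psi)(\mu)=c(\mu)\psi(\mu-v)$ for $\mu\in\cX_N$. Then
\[
\|T\|_\theta\leq\sup_\mu|c(\mu)|\ e^{2\theta|v|}\prod_{i=1}^N(1+4|v_i|).
\]
Moreover, $T(\mu,\lambda)\neq0$ implies $\mu-\lambda-v\in\cC$.
\end{lemma}

\begin{proof}
The only possible entry in row $\mu$ is at the increasing rearrangement $\lambda$ of $\mu-v$. Increasing rearrangement minimizes all partial sums, which gives the last claim. Also $h(\lambda)-h(\mu)\leq2|v|$. It thus suffices to show that at most $\prod_i(1+4|v_i|)$ rows lead to a given $\lambda$.

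Choose $i$ with $|v_i|$ maximal. Since $\mu$ is strictly increasing, $\mu_l-v_l$ and $\mu_i-v_i$ are in the order of their labels whenever $|l-i|>2|v_i|$. Hence $\mu_i-v_i=\lambda_{i'}$ with $|i'-i|\leq2|v_i|$, which leaves at most $1+4|v_i|$ choices. Delete $\mu_i$, $v_i$ and $\lambda_{i'}$, and use induction on $N$.
\end{proof}

\subsection{Straightening at fixed particle number}

A zero mode is determined by its coefficients on the roots, cf.\ \cite{ONDS}. We need a quantitative form of this fact. If $\lambda\in\cX_N$ is not a root, let $i$ be the first label with $g\coloneqq\lambda_{i+1}-\lambda_i<q$ and put
\begin{equation}\label{eq:R}
(R\psi)(\lambda)\coloneqq\sum_{u\geq0}p_g(g+2u)\,e^{-\gamma^2u(g+u)}\,\psi(\dots,\lambda_i-u,\lambda_{i+1}+u,\dots).
\end{equation}
For roots put $(R\psi)(\lambda)\coloneqq0$. Up to sign, \eqref{eq:R} equals $(R_{g,s}\psi)(\lambda')$, where $s=\lambda_i+\lambda_{i+1}$ and $\lambda'$ is $\lambda$ with this pair deleted. In particular, $\|R\psi\|^2\leq\langle\psi,\widetilde H_\gamma\psi\rangle$.

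\begin{lemma}\label{lem:straight}
There is a triangular operator $\Gamma$ with $\|\Gamma\|_\theta\leq C_{N,\theta}$ for all $\theta\geq0$, such that $\psi-\Gamma R\psi\in\cG_\Lambda$ for every finite interval $\Lambda$ and every $\psi\in\cH_\Lambda$.
\end{lemma}

\begin{proof}
Let $P$ be multiplication by the indicator function of the roots. Then $R+P=1+G$, where $G$ collects the terms $u\geq1$ in \eqref{eq:R}. An entry $G(\mu,\lambda)$ vanishes unless $\mu-\lambda\in\cC\setminus\{0\}$, and its exponential factor is $e^{-\gamma^2(|\lambda|^2-|\mu|^2)/2}$. Let
\[
G_+(\mu,\lambda)\coloneqq|G(\mu,\lambda)|\,e^{\gamma^2(|\lambda|^2-|\mu|^2)/4}.
\]
Summing Lemma~\ref{lem:shift} over $i$ and $u$ gives $\|G_+\|_\theta\leq C_{N,\theta}$.

If $G^n(\mu,\lambda)\neq0$, then $n\leq A(\mu-\lambda)\leq N^2|\mu-\lambda|$. By \eqref{eq:gauss}, this forces $|\lambda|^2-|\mu|^2\geq n^2/N^4$. Therefore $\|G^n\|_\theta\leq e^{-\gamma_0^2n^2/(4N^4)}\|G_+\|_\theta^n$, and $\Gamma\coloneqq\sum_{n\geq0}(-G)^n$ is an inverse of $R+P$ with the stated bound.

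Since $R$ vanishes on $\cG_\Lambda$, the operator $R+P$ maps $\cG_\Lambda$ injectively into $P\cH_\Lambda$. By \eqref{eq:basis} it is onto. Thus $\psi-\Gamma R\psi=\Gamma P\psi\in\cG_\Lambda$.
\end{proof}

For finite $\Lambda$, this proves \eqref{eq:main} with a constant depending on $N$.

\section{Factorization of the space of zero modes}\label{sec:generator}

We regard $D_k$ as a multiplication operator on $\cH$. The component of $\psi_\lambda$ on which $D_k$ is minimal consists of the configurations with a renewal point at $k$, in the sense of \cite{SW}. It is isolated by applying $t^{D_k}$ and letting $t\to0$. We show that, on the space of zero modes, this singular deformation has a bounded and quasi-local generator.

\subsection{Definition of the generator}

Fix $1\leq k<N$ and write $f(u)=\prod_j(u-w_j)=\sum_{i=0}^Na_iu^i$. The symmetric Laurent polynomials form the ring $\mathbb C[a_0^{\pm1},a_1,\dots,a_{N-1}]$. This ring is preserved by the Euler field
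\[
X\coloneqq\sum_{i<k}(k-i)\,a_i\frac{\partial}{\partial a_i},
\]
which extends uniquely to a derivation of the rational functions of $w$. Put
\[
\tau_{ij}\coloneqq\frac{a_iw_j^i}{w_jf'(w_j)},\qquad\text{so that}\qquad\sum_i\tau_{ij}=0,\qquad\sum_ii\,\tau_{ij}=1 .
\]
Applying $X$ to $f(w_j)=0$ yields
\begin{equation}\label{eq:phi}
\frac{Xw_j}{w_j}=1[j\leq k]+\phi_j,\qquad
\phi_j\coloneqq\begin{cases}-\sum_{i>k}(i-k)\tau_{ij},&j\leq k,\\[2pt]-\sum_{i<k}(k-i)\tau_{ij},&j>k.\end{cases}
\end{equation}
Since $Xa_0=ka_0$, we have $\sum_j\phi_j=0$. From $\Delta=\prod_jw_j^{j-1}\prod_{i<j}(1-w_i/w_j)$ we then obtain $-q\,X\Delta/\Delta=\chi-qk(k-1)/2$, where
\begin{equation}\label{eq:chi}
\chi\coloneqq-q\sum_j(j-k)\phi_j+q\sum_{i<j}\big(1[i\leq k<j]+\phi_i-\phi_j\big)\frac{w_i}{w_j-w_i}.
\end{equation}

To expand these functions in the variables $y_l$, note that
\begin{equation}\label{eq:tau}
\tau_{ij}=(-1)^{i-j}\,M_{ij}\ \hat a_i\ \prod_{l<j}\Big(1-\frac{w_l}{w_j}\Big)^{-1}\prod_{l>j}\Big(1-\frac{w_j}{w_l}\Big)^{-1},
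\end{equation}
where, for the pairs $(i,j)$ occurring in \eqref{eq:phi},
\[
M_{ij}=\begin{cases}\prod_{l=j+1}^{i}w_j/w_l,&j\leq k<i,\\[2pt]\prod_{l=i+1}^{j-1}w_l/w_j,&i<k<j,\end{cases}
\qquad\quad
\hat a_i=\sum_{\substack{I\subseteq[1,i],\ I'\subseteq(i,N]\\|I|=|I'|}}\frac{\prod_{l\in I}w_l}{\prod_{l\in I'}w_l}.
\]
Thus $\phi_j=\sum_v\phi_j(v)w^v$ and $\chi=\sum_v\chi(v)w^v$ as formal power series, supported on those $v\in\cC$ with $D_k(v)\geq1$.

\begin{defn}
For such $v$ and $\mu\in\cX_N$, let
\begin{equation}\label{eq:Y}
(Y_{k,v}\psi)(\mu)\coloneqq\Big(\chi(v)+\sum_j\phi_j(v)(\mu_j-v_j-\mu_k)\Big)\,e^{-\gamma^2|v|^2/2-\gamma^2A_\mu(v)}\,\psi(\mu-v),
\end{equation}
and $Y_k\coloneqq\sum_vY_{k,v}$.
\end{defn}

By Lemma~\ref{lem:shift}, each $Y_{k,v}$ is triangular and raises $D_k$ by at least one.

\subsection{Key estimate}

\begin{theorem}\label{thm:key}
Let $\eta\coloneqq\gamma_0^2/4$. For all $N$ and $1\leq k<N$:
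\begin{enumerate}
\item $\sum_ve^{\eta A(v)}\|Y_{k,v}\|_\theta\leq C_\theta$ for every $\theta\geq0$. The bound persists if the matrix elements of the $Y_{k,v}$ are multiplied by numbers of modulus at most one.
\item $Y_{k,v}\in\cA_{[k-3A(v),\,k+3A(v)]}$.
\item If $v$ is supported in an interval $W$ of labels, the coefficient in \eqref{eq:Y} equals the one for the system consisting of the particles in $W$ alone.
\item $(D_k+Y_k)\,\cG_\Lambda\subseteq\cG_\Lambda$ for every interval $\Lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
1.~On power series $F=\sum_{v\in\cC}F(v)w^v$ we use the norm
\[
\|F\|_*\coloneqq\sum_v|F(v)|\,e^{-\eta A(v)}\prod_i(1+4|v_i|),
\]
which is submultiplicative. For $i<j$,
\begin{equation}\label{eq:geom}
\Big\|\frac{w_i}{w_j-w_i}\Big\|_*=\sum_{n\geq1}(1+4n)^2e^{-\eta n(j-i)}\leq Ce^{-\eta(j-i)} .
\end{equation}
The two products in \eqref{eq:tau} together thus have norm at most $\prod_{d\geq1}(1+Ce^{-\eta d})^2\leq C$. The term $(I,I')$ of $\hat a_i$ has area $\sum_{l\in I\cup I'}|l-i-\frac12|$, so
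\[
\|\hat a_i\|_*\leq\prod_{l\in\Z}\big(1+5e^{-\eta|l-1/2|}\big)\leq C .
\]
If $M_{ij}$ has $d$ factors, then $d\geq\max\{|i-k|,|j-k|\}$ and $\|M_{ij}\|_*=(1+4d)5^de^{-\eta d(d+1)/2}$. This decays faster than any exponential, however small $\eta$ is. Consequently $\sum_j(1+|j-k|)\|\phi_j\|_*\leq C$. By \eqref{eq:chi} and \eqref{eq:geom}, also $\|\chi\|_*\leq C$.

If $\phi_j(v)\neq0$, the factor $M_{ij}$ shows that all bonds between the labels $j$ and $k$ are bonds of $v$. Hence $|\mu_j-\mu_k|\leq A_\mu(v)$. Moreover $|v_j|\leq A(v)\leq A_\mu(v)$. Since $A_\mu(v)e^{-\gamma^2A_\mu(v)}\leq Ce^{-2\eta A(v)}$, the coefficient in \eqref{eq:Y} is at most
\[
C\Big(|\chi(v)|+\sum_j|\phi_j(v)|\Big)e^{-2\eta A(v)}e^{-\gamma_0^2|v|^2/2}
\]
in modulus. The claim follows from Lemma~\ref{lem:shift}, because $e^{2\theta|v|-\gamma_0^2|v|^2/2}\leq C_\theta$. Multiplying the matrix elements only changes the function $c$ in that lemma.

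2.~We first check that the bonds of every $v$ which occurs form an interval containing $k$. The bonds of $M_{ij}$ are $[j,i-1]$ or $[i+1,j-1]$. Those of a non-constant term of $\hat a_i$ form an interval containing $i$. Those of a non-constant term of one of the geometric series in \eqref{eq:tau} form an interval containing $j-1$ or $j$. Each of these intervals overlaps or adjoins the first one. The further factors in \eqref{eq:chi} attach in the same way, and the terms with $1[i\leq k<j]$ have bonds $[i,j-1]$.

With $A=A(v)$, it follows that $v$ is supported in $[k-A+1,k+A]$, and the coefficient in \eqref{eq:Y} depends only on these labels. Since $|v_i|\leq A$, sorting $\mu-v$ does not affect the labels up to $k-2A$ or beyond $k+2A$.

3.~Let $W=[a,b]$ and set $y_l=0$ for all $l\notin[a,b-1]$. This preserves the coefficients of $w^v$. It annihilates $M_{ij}$ unless $j\in W$ and $a-1\leq i\leq b$, and in that case it turns \eqref{eq:tau} into the corresponding expression for the variables $w_a,\dots,w_b$. The same then holds for \eqref{eq:phi} and \eqref{eq:chi}, which involve only differences of labels.

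4.~Let $\Psi=\Delta^qF$ be the wavefunction of $\psi\in\cG_\Lambda$. Then
\[
\Delta^q\Big(XF+\frac{qk(k-1)}2F\Big)=\sum_{j\leq k}w_j\partial_j\Psi+\sum_j\phi_j\,w_j\partial_j\Psi+\chi\Psi .
\]
The left side is a zero mode. Expand the right side and take the coefficient of $w^\mu$ for $\mu\in\cX_N$. By \eqref{eq:wave}, \eqref{eq:gauss} and $\sum_j\phi_j=0$, it equals $e^{-\gamma^2|\mu|^2/2}\big((D_k+Y_k)\psi\big)(\mu)$. Thus $(D_k+Y_k)\psi\in\cG$. This vector lies in $\cH_\Lambda$ by triangularity.
\end{proof}

\subsection{Factorization over blocks}\label{sec:blocks}

Let $r\geq8$ be an even integer, to be chosen at the end, and let $N>r$. Choose labels
\[
1=k_0<k_1<\dots<k_M=N,\qquad r\leq k_j-k_{j-1}\leq2r .
\]
The $j$th \emph{block} $I_j$ consists of the labels strictly between $k_{j-1}$ and $k_j$. For fixed positions of all other particles, let $\Pi_j$ act on the particles in $I_j$ as the orthogonal projection onto their zero modes in the orbitals $[\lambda_{k_{j-1}}+q,\lambda_{k_j}-q]$. The $\Pi_j\in\cA_{[k_{j-1},k_j]}$ are commuting orthogonal projections. They do not move $\lambda_1$ or $\lambda_N$. We write $\Pi_J\coloneqq\prod_{j\in J}\Pi_j$ and $\Pi\coloneqq\Pi_{[1,M]}$.

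Let $D$ and $Y$ be the sums of $D_k$ and $Y_k$ over all $k\in[1,N-1]$ of the form $k_j-1$ or $k_j$. For $t\in[0,1]$ define $Z(t)$ and $S(t)$ by
\begin{equation}\label{eq:S}
Z(t)(\mu,\lambda)\coloneqq-t^{D(\mu)-D(\lambda)-1}\,Y(\mu,\lambda),\qquad S'(t)=Z(t)S(t),\qquad S(0)=1 .
\end{equation}
The exponent of $t$ is non-negative on all non-zero entries. Hence $Z(t)$ is a sum of terms $Z_{k,v}(t)$, polynomial in $t$, which satisfy items 1 and 2 of Theorem~\ref{thm:key}. In particular, $Z(t)$ is norm continuous. Both $S(t)$ and $S(t)^{-1}$ are bounded and triangular. We set $S\coloneqq S(1)$.

\begin{prop}\label{prop:factor}
For every finite interval $\Lambda$, we have $S\,\Pi\,\cH_\Lambda=\cG_\Lambda$.
\end{prop}

\begin{proof}
For the roots $\lambda$ in $\Lambda$, the vectors $\psi_\lambda(t)\coloneqq t^{D-D(\lambda)}\psi_\lambda$ are polynomial in $t$. Their leading terms are distinct and independent of $t$, so they are linearly independent for every $t\in[0,1]$. Let $\cG_\Lambda(t)$ be their span. For $t>0$, item 4 of Theorem~\ref{thm:key} gives
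\[
\psi_\lambda'(t)-Z(t)\psi_\lambda(t)=t^{D-D(\lambda)-1}\big(D-D(\lambda)+Y\big)\psi_\lambda\in\cG_\Lambda(t).
\]
The derivatives of the vectors $S(t)^{-1}\psi_\lambda(t)$ thus lie in the span of these vectors. This span is therefore constant on $(0,1]$, and by continuity on $[0,1]$. Hence $\cG_\Lambda=S\,\cG_\Lambda(0)$.

It remains to identify $\cG_\Lambda(0)$, which is the product rule of \cite{JLS,BR,SW}. The part of $\Psi_\lambda$ with minimal $D$ is obtained by setting $y_k=0$ in $w^{-\lambda}\Psi_\lambda$ for all $k$ which enter $D$. In $\Delta^q$ this leaves the factors $(1-w_i/w_l)^q$ with $i,l$ in a common block. In $m_b$ it leaves the permutations of $b$ within the blocks. The result is
\[
\prod_{j=0}^Mw_{k_j}^{\lambda_{k_j}}\ \prod_{j=1}^M\Psi_{\lambda_{I_j}}(w_{I_j}).
\]
Now $\lambda$ is a root if and only if each $\lambda_{I_j}$ is a root in $[\lambda_{k_{j-1}}+q,\lambda_{k_j}-q]$. By \eqref{eq:basis}, applied to each block, the $\psi_\lambda(0)$ form a basis of $\Pi\cH_\Lambda$.
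\end{proof}

It follows that the operators
\begin{equation}\label{eq:B}
B_j\coloneqq S(1-\Pi_j)S^{-1},\qquad 1\leq j\leq M,
\end{equation}
are commuting idempotents which leave $\cH_\Lambda$ invariant. For finite $\Lambda$, their common kernel in $\cH_\Lambda$ is $\cG_\Lambda$.

\subsection{Locality of the idempotents}

For $0\leq j\leq M$, let $Z_j^0(t)$ be the sum of the $Z_{k,v}(t)$ with $k\in\{k_j-1,k_j\}$ and $A(v)\leq r/8$. It belongs to $\cA_{[k_j-r/2,\,k_j+r/2]}$, and $\|Z_j^0(t)\|\leq C_0$ with $C_0$ independent of $r$. These algebras commute for different $j$. The evolution generated by $Z^0\coloneqq\sum_jZ_j^0$ is therefore a product $S^0(t)=\prod_jS_j^0(t)$ of commuting factors with $\|S_j^0(t)^{\pm1}\|\leq e^{C_0}$. All factors other than $S^0_{j-1}$ and $S^0_j$ commute with $\Pi_j$. Hence the commuting idempotents $B_j^0\coloneqq S^0(1)(1-\Pi_j)S^0(1)^{-1}$ satisfy
\begin{equation}\label{eq:B0}
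B_j^0\in\cA_{[k_{j-1}-r/2,\,k_j+r/2]},\qquad\|B_j^0\|\leq K\coloneqq e^{4C_0}.
\end{equation}

For an interval $J=[i,j]\subseteq[1,M]$ of blocks, let $\fA_J\coloneqq\cA_{[k_{i-1},k_j]}$. In this definition we replace $k_0$ by $0$ and $k_M$ by $N+1$, so that $\fA_{[1,M]}$ contains all bounded operators. The algebras of disjoint intervals commute. We measure localization near the $j$th block by
\[
\|O\|_{j,\kappa}\coloneqq\inf\Big\{\sum_{J\ni j}e^{\kappa|J|}\|O_J\|\ :\ O=\sum_{J\ni j}O_J,\ O_J\in\fA_J\Big\}.
\]

\begin{lemma}\label{lem:local}
Let $\kappa_0\coloneqq4C_0+1$. For every $\kappa\geq0$ there is $r_\kappa$ such that for $r\geq r_\kappa$, all $j$ and all $O$,
\[
\|S^{\pm1}OS^{\mp1}\|_{j,\kappa}\leq C_\kappa\|O\|_{j,\kappa+\kappa_0},\qquad\quad\|B_j-B_j^0\|_{j,\kappa}\leq C_\kappa e^{-\eta r/16}.
\]
\end{lemma}

\begin{proof}
Conjugating an element of $\fA_J$ by $S^0(t)^{\pm1}$ involves $|J|+1$ factors and enlarges $J$ by at most one block on each side. Hence
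\begin{equation}\label{eq:conj0}
\|S^0(t)^{\pm1}OS^0(t)^{\mp1}\|_{j,\kappa}\leq e^{2\kappa}\|O\|_{j,\kappa+4C_0}.
\end{equation}

Write $S(t)=S^0(t)U(t)$. Then $U'=\Phi U$ with $\Phi=(S^0)^{-1}(Z-Z^0)S^0$. Consider the term of $\Phi$ coming from $Z_{k,v}$ with $k\in\{k_i-1,k_i\}$ and $A=A(v)>r/8$. It lies in some $\fA_J$, where $J$ contains a block adjacent to $k_i$ and $|J|\leq4+8A/r\leq40A/r$. Its norm is at most $e^{4C_0|J|}\|Z_{k,v}\|$. Every $l\in J$ satisfies $|l-i|\leq|J|$. If $40(\kappa+2+4C_0)/r\leq\eta/2$, Theorem~\ref{thm:key} therefore gives a decomposition $\Phi=\sum_J\Phi_J$ with
\[
\sum_{J\ni l}e^{(\kappa+1)|J|}\|\Phi_J(t)\|\leq\sum_ie^{-|l-i|}\sum_{k\in\{k_i-1,k_i\}}\ \sum_{A(v)>r/8}e^{\eta A(v)/2}\|Z_{k,v}(t)\|\leq Ce^{-\eta r/16}\eqqcolon\varepsilon
\]
for all $l$ and $t$.

Only intersecting intervals contribute to a commutator. Using $xe^{-sx}\leq1/(es)$, we find
\[
\|[\Phi(t),O]\|_{j,\kappa'}\leq\frac{2\varepsilon}{e(\kappa''-\kappa')}\|O\|_{j,\kappa''}\qquad\text{for }\kappa\leq\kappa'<\kappa''\leq\kappa+1 .
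\]
The $n$th term in the Dyson series of $U(1)^{\pm1}OU(1)^{\mp1}$ is an $n$-fold commutator, integrated over a simplex of volume $1/n!$. We apply the last bound $n$ times with $\kappa''-\kappa'=1/n$. Since $(n/e)^n\leq n!$, that term has norm at most $(2\varepsilon)^n\|O\|_{j,\kappa+1}$. For $\varepsilon\leq1/4$ we conclude
\[
\|U(1)^{\pm1}OU(1)^{\mp1}-O\|_{j,\kappa}\leq4\varepsilon\|O\|_{j,\kappa+1}.
\]
As $\kappa$ was arbitrary, this bound and \eqref{eq:conj0} imply both claims.
\end{proof}

\section{The spectral gap of commuting idempotents}\label{sec:idem}

This section does not depend on the preceding ones. The main observation is that a vector violating a single constraint $B_m$ is repaired by $1-B_m$, which creates no new violations.

\subsection{Proof of Theorem~\ref{thm:idem}}

Let $P_J$ be the orthogonal projection onto $\bigcap_{j\in J}\ker B_j$. Put $L_0\coloneqq1$, $L_m\coloneqq P_{[1,m]}$ and $E_m\coloneqq L_{m-1}-L_m$. The $E_m$ are mutually orthogonal projections with sum $1-L_M$. If $i\geq m+2$, then $B_i$ and $B_i^*$ leave $\ran L_m$ invariant, so they commute with $L_m$.

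Fix $\ell\in\mathbb N$. For $1\leq n\leq M$, let $a=\max\{1,n-\ell+1\}$ and $P_n\coloneqq P_{[a,n]}$. We claim that
\begin{equation}\label{eq:mart}
\|E_nP_n\|^2\leq(1-K^{-2})^\ell .
\end{equation}
For $a=1$ the left side is zero. Otherwise, take $\zeta\in\ran P_n$ and put $d_m\coloneqq\|(L_m-L_n)\zeta\|^2$. For $a-1\leq m\leq n-1$, the vector $u=L_{m-1}\zeta$ is annihilated by $B_i$ for $i<m$. It is also annihilated by $B_i$ for $m<i\leq n$, because these operators commute with $L_{m-1}$ and annihilate $\zeta$. Hence $(1-B_m)u\in\ran L_n$, and
\[
d_{m-1}=\dist(u,\ran L_n)^2\leq\|B_mu\|^2=\|B_m(L_{m-1}-L_m)\zeta\|^2\leq K^2(d_{m-1}-d_m).
\]
Thus $d_m\leq(1-K^{-2})d_{m-1}$ for $\ell$ consecutive values of $m$. Since $d_{a-2}\leq\|\zeta\|^2$ and $d_{n-1}=\|E_n\zeta\|^2$, this proves \eqref{eq:mart}.

The rest is the martingale argument of \cite{Nachtergaele}. The projection $P_n$ commutes with $L_M$ and with every $E_m$ for $m\notin[a-1,n]$. Therefore $E_nP_n=E_nP_n\sum_{m=a-1}^nE_m$, where $E_0\coloneqq0$, and
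\[
\|E_n\psi\|\leq\|(1-P_n)\psi\|+(1-K^{-2})^{\ell/2}\Big(\sum_{m=a-1}^n\|E_m\psi\|^2\Big)^{1/2}.
\]
Choose $\ell$ with $(\ell+1)(1-K^{-2})^\ell\leq1/4$. Taking the $\ell^2$-norm in $n$ gives
\[
\|(1-L_M)\psi\|^2\leq4\sum_n\|(1-P_n)\psi\|^2 .
\]
Finally, $\prod_{j=a}^n(1-B_j)\psi\in\ran P_n$. Telescoping this product gives $\|(1-P_n)\psi\|\leq(1+K)^\ell\sum_{j=a}^n\|B_j\psi\|$. The theorem follows with $C_K=4\ell^2(1+K)^{2\ell}$. \qed

\subsection{Idempotents with tails}

\begin{prop}\label{prop:tails}
For all $K\geq1$ and $K'<\infty$ there is $\varepsilon>0$ with the following property. Let $B_1^0,\dots,B_M^0$ satisfy the hypotheses of Theorem~\ref{thm:idem}, and let $B_1,\dots,B_M$ be commuting idempotents with
\[
\max_j\|B_j-B_j^0\|\leq\varepsilon,\qquad\max_i\sum_j|i-j|\,\|[B_i,B_j^*]\|\leq K' .
\]
Then $\dist\big(\psi,\bigcap_j\ker B_j\big)^2\leq8C_K\sum_j\|B_j\psi\|^2$ for all $\psi$.
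\end{prop}

\begin{proof}
Put $c\coloneqq1/(4C_K)$ and fix a positive integer $n\geq2K'/c$. Choose $\varepsilon\leq1$ such that $\varepsilon\big(n(K+2)^n+\sqrt{nC_K}\big)\leq1/2$.

Let $J$ be an interval of at most $n$ indices and $\mathsf H_J\coloneqq\sum_{j\in J}B_j^*B_j$. Set $\Theta=\prod_{j\in J}(1-B_j)$ and $\Theta^0=\prod_{j\in J}(1-B_j^0)$. Let $P^0$ be the orthogonal projection onto $\ran\Theta^0=\bigcap_{j\in J}\ker B_j^0$. If $\psi$ is orthogonal to $\ker\mathsf H_J=\ran\Theta$, then
\[
\|P^0\psi\|^2=\langle\psi,(\Theta^0-\Theta)P^0\psi\rangle\leq\varepsilon n(K+2)^n\|\psi\|\,\|P^0\psi\| .
\]
By Theorem~\ref{thm:idem},
\[
\|(1-P^0)\psi\|\leq\sqrt{C_K}\,\big(\langle\psi,\mathsf H_J\psi\rangle^{1/2}+\varepsilon\sqrt n\,\|\psi\|\big).
\]
Together these give $c\|\psi\|^2\leq\langle\psi,\mathsf H_J\psi\rangle$. Thus $\mathsf H_J^2\geq c\,\mathsf H_J$.

Following \cite{Knabe}, we sum this inequality over the windows $J=[a,a+n-1]\cap[1,M]$ with $a\in\Z$. For $\mathsf H=\mathsf H_{[1,M]}$ this yields
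\[
\mathsf H^2-c\,\mathsf H\geq\sum_{i,j}\min\Big\{1,\frac{|i-j|}n\Big\}\,B_i^*B_iB_j^*B_j .
\]
Since $B_i$ and $B_j$ commute,
\[
B_i^*B_iB_j^*B_j=(B_iB_j)^*B_iB_j+B_i^*[B_i,B_j^*]B_j .
\]
The first term is non-negative. By Schur's test, the second terms contribute at least $-(K'/n)\mathsf H$. Hence $\mathsf H^2\geq\frac c2\mathsf H$, which is the claim.
\end{proof}

\section{Implications for the pseudopotential}\label{sec:compare}

It remains to bound $\sum_j\|B_j\psi\|^2$ by the energy, for the operators \eqref{eq:B}. We approximate $B_j$ by an operator which involves a bounded number of particles and still annihilates all zero modes. Lemma~\ref{lem:straight} bounds the approximant by the energy, and the error is bounded by the $B_i$ themselves. In the next two subsections we work on the infinite cylinder.

\subsection{Operators which annihilate the zero modes}

\begin{lemma}\label{lem:relative}
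Let $\kappa_1\coloneqq3\kappa_0+2$. There is $C<\infty$ such that for all sufficiently large $r$, every bounded $O$ which vanishes on $\cG$ satisfies
\[
\|O\psi\|\leq C\,\|O\|_{j,\kappa_1}\sum_{i=1}^Me^{-|i-j|}\|B_i\psi\|\qquad\text{for all $j$ and all }\psi\in\cH .
\]
\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{eq:extend}
\|T\Pi_J\|=\|T\Pi\|\qquad\text{for }T\in\fA_J .
\end{equation}
Indeed, fix the positions of the particles which separate $J$ from the other blocks. Then $T\Pi_J$ and $\Pi_{[1,M]\setminus J}$ act on different tensor factors. The latter projection is non-zero, because on the infinite cylinder the remaining particles can be placed far apart.

By Proposition~\ref{prop:factor} and density, $\widetilde O\coloneqq S^{-1}OS$ satisfies $\widetilde O\Pi=0$. Let $\kappa=2\kappa_0+2$. Lemma~\ref{lem:local} provides a decomposition $\widetilde O=\sum_{J\ni j}\widetilde O_J$ with $\sum_Je^{\kappa|J|}\|\widetilde O_J\|\leq\nu\coloneqq C\|O\|_{j,\kappa_1}$. Put $J_d\coloneqq[j-d,j+d]\cap[1,M]$ and $O_d\coloneqq\sum_{J\subseteq J_d}\widetilde O_J$, with $O_{-1}\coloneqq0$. By \eqref{eq:extend},
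\[
\|O_d\Pi_{J_d}\|=\|(O_d-\widetilde O)\Pi\|\leq\|O_d-\widetilde O\|\leq\nu e^{-\kappa(d+1)} .
\]
The operators
\[
T_d\coloneqq O_d(1-\Pi_{J_d})-O_{d-1}(1-\Pi_{J_{d-1}})\in\fA_{J_d},\qquad0\leq d\leq M,
\]
therefore satisfy $\|T_d\|\leq3\nu e^{-\kappa d}$. Their sum is $\widetilde O(1-\Pi)=\widetilde O$, and $T_d\Pi_{J_d}=0$. Telescoping $1-\Pi_{J_d}$ and conjugating by $S$, we get
\[
O=\sum_d\sum_{i\in J_d}\big(S\,T_d\,\Pi_{J_d\cap[1,i)}\,S^{-1}\big)B_i .
\]
By Lemma~\ref{lem:local}, the operator in brackets has norm at most $Ce^{\kappa_0(2d+1)}\|T_d\|\leq C\nu e^{-2d}$. Summing over $d\geq|i-j|$ finishes the proof.
\end{proof}

\subsection{Approximation by few-body operators}

Let $W=[a,b]\subseteq[1,N]$ consist of $n$ labels. An \emph{environment} is a pair $\omega=(\omega^-,\omega^+)$ with $\omega^-=(\mu_1,\dots,\mu_{a-1})$ and $\omega^+=(\mu_{b+1},\dots,\mu_N)$ for some $\mu\in\cX_N$. Let $[p,p']$ be the interval of orbitals strictly between $\omega^-$ and $\omega^+$. It is unbounded on any side where the environment is empty. Let $h_\omega$ be the corresponding overhang on $\cX_n$. For $\psi\in\cH$, put
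\[
\psi_\omega(\lambda)\coloneqq\psi(\omega^-,\lambda,\omega^+)\qquad\text{for all }\lambda\in\cX_n .
\]
This includes those $\lambda$ which overlap with the range of the environment. The \emph{lift} of an $n$-particle operator $T$ is defined by
\[
(\widehat T\psi)(\omega^-,\lambda,\omega^+)\coloneqq(T\psi_\omega)(\lambda)\qquad\text{for }h_\omega(\lambda)=0 .
\]
The wavefunction of $\psi_\omega$ is a multiple of a Laurent coefficient of $\Psi$ in the variables outside $W$. So $\psi_\omega$ is a zero mode if $\psi$ is. Consequently, if $T$ annihilates the $n$-particle zero modes, then $\widehat T$ vanishes on $\cG$.

We will use the following count twice. Suppose that an increasing tuple $\xi$ is the disjoint union of an environment $\omega$ and a subset of $[p-u,p'+u]$. Then $\omega^-$ contains the first $a-1-u$ entries of $\xi$ and is contained in the first $a-1+u$. The same holds for $\omega^+$ from the right. Hence
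\begin{equation}\label{eq:count}
\text{for given $W$, $\xi$ and $u$, there are at most $16^u$ such environments.}
\end{equation}

Now let $W_j\coloneqq[k_{\max\{j-2,0\}},k_{\min\{j+1,M\}}]$, which has at most $6r+1$ labels. Apply the construction of Section~\ref{sec:generator} to the particles in $W_j$ alone, with the same blocks. Let $\beta_j$ and $\beta_j^0$ be the resulting analogues of $B_j$ and $B_j^0$. By Proposition~\ref{prop:factor}, $\beta_j$ annihilates the zero modes of this subsystem. Thus $\widehat\beta_j$ vanishes on $\cG$.

\begin{lemma}\label{lem:lift}
For all $j$ and all finitely supported $\psi\in\cH$,
\begin{equation}\label{eq:lift}
\|\widehat\beta_j-B_j^0\|_{j,\kappa_1}\leq Ce^{-\eta r/8},\qquad\quad\sum_{j=1}^M\|\widehat\beta_j\psi\|^2\leq C_r\,\langle\psi,\widetilde H_\gamma\psi\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\theta\coloneqq2\kappa_1+2$ and write $W_j=[a,b]$.

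\emph{Step 1: locality of lifts.} Decompose $\widehat T=\sum_{u\geq0}\widehat T_u$, where $\widehat T_u$ is defined with $1[h_\omega=u]\psi_\omega$ in place of $\psi_\omega$. We have
\[
\big\|1[h_\omega=0]\,T\,1[h_\omega=u]\big\|\leq e^{-\theta u}\|T\|_\theta,\qquad\sum_\omega\big\|1[h_\omega=u]\psi_\omega\big\|^2\leq16^u\|\psi\|^2,
\]
the second bound by \eqref{eq:count}. Thus $\|\widehat T_u\|\leq(4e^{-\theta})^u\|T\|_\theta$. Moreover $\widehat T_u\in\cA_{[a-u-1,\,b+u+1]}\subseteq\fA_J$ for some $J\ni j$ with $|J|\leq2u+5$. Since $4e^{2\kappa_1-\theta}<1$, we conclude
\begin{equation}\label{eq:liftnorm}
\|\widehat T\|_{j,\kappa_1}\leq C\|T\|_\theta .
\end{equation}

\emph{Step 2: the first bound.} In the subsystem, the generator $Z$ involves at most six values of $k$. By Theorem~\ref{thm:key}, $\|Z\|_\theta+\|Z^0\|_\theta\leq C$ and $\|Z-Z^0\|_\theta\leq Ce^{-\eta r/8}$ there. The projection $\Pi_j$ commutes with every overhang. Duhamel's formula therefore gives
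\begin{equation}\label{eq:duhamel}
\|\beta_j\|_\theta\leq C,\qquad\|\beta_j-\beta_j^0\|_\theta\leq Ce^{-\eta r/8}.
\end{equation}

The operator $\beta_j^0$ is built from the subsystem's $Z_{j-1}^0(t)$, $Z_j^0(t)$ and $\Pi_j$. These do not move an end particle of $W_j$ on any side where the environment is non-empty. They thus commute with all $h_\omega$, and on such operators the lift is multiplicative. They lift to the corresponding operators of the full system. For $\Pi_j$ this is immediate. For $Z_i^0(t)$ it follows from item 3 of Theorem~\ref{thm:key}; the powers of $t$ agree because only $D_{k_i-1}$ and $D_{k_i}$ contribute to the change of $D$. Hence the lift of $\beta_j^0$ is $B_j^0$. The first bound in \eqref{eq:lift} now follows from \eqref{eq:liftnorm} and \eqref{eq:duhamel}.

\emph{Step 3: the second bound.} Lemma~\ref{lem:straight}, applied to the subsystem, gives $\beta_j\psi_\omega=\beta_j\Gamma R\psi_\omega$ with $\|\beta_j\Gamma\|_\theta\leq C_r$. Hence
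\[
\sum_j\|\widehat\beta_j\psi\|^2\leq C_r\sum_j\sum_\omega\sum_\lambda e^{-2\theta h_\omega(\lambda)}\,|(R\psi_\omega)(\lambda)|^2 .
\]
Each non-zero $(R\psi_\omega)(\lambda)$ equals $\pm(R_{g,s}\psi)(\xi)$. Here $g$ and $s$ describe the pair of $\lambda$ selected in \eqref{eq:R}, and $\xi\in\cX_{N-2}$ is the disjoint union of $\omega$ and the other entries of $\lambda$.

Fix $g,s,\xi$ and the value $u=h_\omega(\lambda)$. For each $j$, there are at most $16^u$ pairs $(\omega,\lambda)$ by \eqref{eq:count}. The orbital $(s-g)/2$ lies in $[p-u,p'+u]$, so the number of entries of $\xi$ below it lies in $[a-1-u,b+u]$. Each label belongs to at most four windows $W_j$, so this leaves at most $4(2u+3)$ values of $j$. The triple sum is therefore at most
\[
\sum_{u\geq0}4(2u+3)\,16^ue^{-2\theta u}\ \sum_{g,s}\|R_{g,s}\psi\|^2\leq C\langle\psi,\widetilde H_\gamma\psi\rangle .\qedhere
\]
\end{proof}

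\subsection{Proof of Theorems~\ref{thm:gap} and~\ref{thm:uniform} and of Corollary~\ref{cor:charge}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
The operator $\widetilde H_{\infty,\Lambda}$ has integer spectrum, so we may assume $\gamma<\infty$. Finitely supported vectors are dense, and $\widetilde H_\gamma$ is bounded for fixed $N$. It thus suffices to bound $\dist(\psi,\cG_\Lambda)$ for finite $\Lambda$ and $\psi\in\cH_\Lambda$. We will choose $r$ depending only on $q$ and $\gamma_0$. For $N\leq r$ the claim then follows from Lemma~\ref{lem:straight}. Let $N>r$.

We apply Proposition~\ref{prop:tails} to the restrictions of $B_j^0$ and $B_j$ to the invariant subspace $\cH_\Lambda$. By \eqref{eq:B0} and \eqref{eq:commute}, the restricted $B_j^0$ satisfy the hypotheses of Theorem~\ref{thm:idem}, with $K$ independent of $r$. For large $r$, Lemma~\ref{lem:local} gives $\|B_j\|_{j,1}\leq C$. Intervals $J\ni i$ and $J'\ni j$ can only intersect if $|J|+|J'|>|i-j|$. By \eqref{eq:commute}, the restrictions therefore satisfy $\|[B_i,B_j^*]\|\leq Ce^{-|i-j|}$. So $K'$ is independent of $r$ as well. Finally, $\|B_j-B_j^0\|\leq Ce^{-\eta r/16}$. For all sufficiently large $r$, Propositions~\ref{prop:factor} and~\ref{prop:tails} thus yield
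\begin{equation}\label{eq:step1}
\dist(\psi,\cG_\Lambda)^2\leq8C_K\sum_j\|B_j\psi\|^2 .
\end{equation}

The operator $B_j-\widehat\beta_j$ vanishes on $\cG$. By Lemmas~\ref{lem:local} and~\ref{lem:lift}, $\|B_j-\widehat\beta_j\|_{j,\kappa_1}\leq Ce^{-\eta r/16}$. Lemma~\ref{lem:relative} and Young's inequality give
\[
\Big(\sum_j\|B_j\psi\|^2\Big)^{1/2}\leq\Big(\sum_j\|\widehat\beta_j\psi\|^2\Big)^{1/2}+Ce^{-\eta r/16}\Big(\sum_j\|B_j\psi\|^2\Big)^{1/2},
\]
with $C$ independent of $r$. Fix $r$ so large that \eqref{eq:step1} holds and $Ce^{-\eta r/16}\leq1/2$. Using Lemma~\ref{lem:lift} once more, we arrive at
\[
\dist(\psi,\cG_\Lambda)^2\leq32\,C_K\sum_j\|\widehat\beta_j\psi\|^2\leq32\,C_KC_r\,\langle\psi,\widetilde H_{\gamma,\Lambda}\psi\rangle .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap} and Corollary~\ref{cor:charge}]
By \eqref{eq:equiv}, the operators $H_{\gamma,\Lambda}$ and $\widetilde H_{\gamma,\Lambda}$ have the same kernel. By \eqref{eq:main}, $H_{\gamma,\Lambda}\geq\delta\coloneqq c/C$ on its orthogonal complement, in every particle-number sector. This proves the theorem.

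The interval $\Lambda=\{0,\dots,q(N-1)\}$ contains roots with $N-1$ particles, exactly one root with $N$ particles, and none with $N+1$. By \eqref{eq:basis}, the $N$-particle kernel is spanned by $\Delta^q$, and $E_\Lambda(N-1)=E_\Lambda(N)=0$. The $(N+1)$-particle kernel is trivial, so $E_\Lambda(N+1)\geq\delta$.
\end{proof}

\end{document}
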